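\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\codim}{codim}

\title{Convolutions of dense sets are nearly constant\\ on large subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every set $A \subset \F_2^n$ of density $\alpha$ there is a subspace of dimension about $n/\log^{O(1)}(2/\alpha)$ on whose non-zero elements $1_A*1_A$ is constant up to a small relative error, and essentially at least as large as its mean. Similarly, the sumset of any two sets of density $\alpha$ contains an affine subspace of this dimension. The previous bounds that were linear in $n$ had the shape $\alpha n$, so the dependence on the density improves exponentially. Both statements are optimal apart from the power of the logarithm.

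These results follow from a form of the Kelley--Meka $L^p$-estimate in which the codimension is linear in $p$. The proof replaces almost-periodicity by an entropy inequality for sums of spread random variables, which we derive from the Polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}

A recurring theme in additive combinatorics is that convolution makes indicator functions smooth, so that sumsets contain algebraic structure. With three or more summands this is known in a strong form. If $A \subset \F_2^n$ has density $\alpha$, then $4A$ contains a subspace of codimension polylogarithmic in $1/\alpha$, by a theorem of Sanders \cite{Sa12} that has recently been sharpened \cite{Fei,HKL}, and $3A$ contains an affine subspace of similar codimension by the work of Kelley and Meka \cite{KM}. Two summands are much harder to handle, since a two-fold convolution can behave badly at individual points. Sisask \cite{Si} showed that this difficulty disappears for sets of bounded VC-dimension. Write $\mu_A = 1_A/\alpha$ and normalise convolutions as averages, so that
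\[ \mu_A*\mu_A(x) = \frac{\abs{A\cap(A+x)}}{\alpha^2 2^n} \]
has mean $1$ and maximum $1/\alpha$. The following is a special case of \cite[Theorem 7.1]{Si}.

\begin{theorem}[Sisask]\label{thm:sisask}
Let $\epsilon\in(0,1)$. Suppose that $A\subset\F_2^n$ has density $\alpha$ and that the family of its translates has VC-dimension at most $k$. Then there is a subspace of codimension at most $Ck\log(2/\epsilon\alpha)$ on which $(1-\epsilon)/\alpha \leq \mu_A*\mu_A \leq 1/\alpha$.
\end{theorem}

As is discussed in \cite{Si}, far less is known for general sets, even if one asks only for the convolution to be non-zero. Green \cite{Gr05} proved that $A+A$ contains a subspace of dimension about $c\alpha^2 n$, and Sanders \cite{Sa11} improved this to $c\alpha n$. Croot, {\L}aba and Sisask \cite{CLS} obtained a comparable bound for two different sets. These results give nothing once $\alpha$ is below $1/n$, whereas the theorems for three or more summands work down to densities $\exp(-n^c)$.

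Our main theorem brings two summands into the same range, and it does so with the pointwise control of Theorem \ref{thm:sisask}. We abbreviate $\cL(\alpha) = \log(2/\alpha)$.

\begin{theorem}\label{thm:main}
Let $\epsilon\in(0,1)$ and let $A\subset\F_2^n$ have density $\alpha$. Then there are a number $\kappa\geq 1$ and a subspace $W$ with
\[ \dim W \geq \left\lfloor c\,\big(\epsilon/\cL(\alpha)\big)^{C}\, n \right\rfloor \]
such that $\abs{\mu_A*\mu_A(w)-\kappa}\leq\epsilon\kappa$ for every non-zero $w\in W$. In particular, every element of $W$ has at least $(1-\epsilon)\alpha^2 2^n$ representations as a sum of two elements of $A$.
\end{theorem}

For two different sets we have the following.

\begin{theorem}\label{thm:twosets}
If $A,B\subset\F_2^n$ have densities $\alpha$ and $\beta$, then $A+B$ contains an affine subspace of dimension at least $\lfloor cn/\cL(\alpha\beta)^C\rfloor$.
\end{theorem}

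Some power of the logarithm is needed in both theorems: we show in Section \ref{sec:examples} that neither holds with an exponent smaller than $1$. The exponent that we obtain is $8001$, and we have not tried to optimise it.

We deduce these results from an $L^p$-estimate, by a route that goes back to Bourgain \cite{Bo} and is also the one taken in \cite{CLS}. Control in $L^p$ leaves an exceptional set of density $2^{-p}$, and such a set can be avoided by a subspace of dimension about $p$. To reach dimension linear in $n$, one therefore needs an estimate whose cost is linear in $p$.

\begin{theorem}\label{thm:Lp}
Let $\epsilon\in(0,1)$ and $p\geq1$, and let $A\subset\F_2^n$ have density $\alpha$. Then there are a number $\kappa\geq1$ and a subspace $V$ of codimension at most $Cp\,(\cL(\alpha)/\epsilon)^C$ such that
\[ \norm{\mu_A*\mu_A-\kappa}_{L^p(V)}\leq\epsilon\kappa. \]
\end{theorem}

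Theorem \ref{thm:LpTwo} is a version for two sets. The linear dependence on $p$ is optimal.

Earlier estimates were either linear in $p$ or polylogarithmic in $1/\alpha$, but not both. Croot--Sisask almost-periodicity \cite{CS,CLS} is linear in $p$, but making its error small compared with the mean of the convolution costs a power of $1/\alpha$. The Kelley--Meka method \cite{KM,BS} is polylogarithmic in $1/\alpha$, but it applies almost-periodicity to auxiliary sets of density about $\alpha^p$. It therefore loses a higher power of $p$, and it gives subspaces of dimension only $n^c$. Sharper almost-periodicity results do not seem able to remove this loss. Hosseini, Kelley and Lovett \cite[Theorem 4]{HKL} show that for two-fold convolutions the codimension in such a result must sometimes be quadratic in the logarithm of the density.

Behind Theorem \ref{thm:Lp} is the following inequality, which bounds the high moments of a convolution by its averages on subspaces.

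\begin{theorem}[Moment inequality]\label{thm:moment}
Let $A\subset\F_2^n$ have density $\alpha$ and put $g=\mu_A*\mu_A$. For every subspace $V$, every $q\geq1$ and every $\theta>0$,
\[ \log\norm{g}_{L^q(V)} \leq \max_{V'\leq V}\Big(\log \E_{V'}\, g-\theta\codim_V V'\Big)+C(\theta q)^{c}\log(1/\alpha). \]
\end{theorem}

We prove this by halving the exponent $q$ repeatedly. Each halving combines the sifting argument of Kelley and Meka with an entropy inequality, Theorem \ref{thm:flat}. That inequality says that if a random variable is not concentrated in any quotient, then adding an independent copy removes all but a polynomially small fraction of its entropy deficiency. The only deep input is the Polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}, whose fibring identity and `endgame' we also borrow.

The closest earlier work to Theorem \ref{thm:flat} is that of Cohen and Zakharov \cite{CZ}, who took the methods of \cite{GGMT} beyond the regime of small doubling. They showed that the entropy of a sum becomes nearly additive modulo a subspace of dimension proportional to the entropy, and Park \cite{Pa} gave an exponential bound for the constant of proportionality. Our Lemma \ref{lem:global} is a counterpart of the local-to-global step in \cite[Section 5]{CZ}. Theorem \ref{thm:flat} differs from these results in measuring everything by the deficiency, which can be far smaller than the entropy, and in having polynomial bounds. We need both features.

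We record two further consequences. The first is a bound of the strength predicted by the Polynomial Bogolyubov--Ruzsa Conjecture with respect to the density of one of three summands, at a polylogarithmic cost in the other two.

\begin{corollary}\label{cor:three}
If $A,B,S\subset\F_2^n$ have densities $\alpha,\beta,\sigma$, then $A+B+S$ contains an affine subspace of codimension at most $C\,\cL(\sigma)\,\cL(\alpha\beta)^C$.
\end{corollary}

The second concerns sets of small doubling.

\begin{corollary}\label{cor:doubling}
If $A\subset\F_2^n$ satisfies $\abs{A+A}\leq K\abs{A}$, then $A+A$ contains a subspace of dimension at least $\lfloor c\log\abs{A}/(\log 2K)^C\rfloor$.
\end{corollary}

\subsection*{Paper layout}
Section \ref{sec:flat} contains the proof of the entropy inequality. In Section \ref{sec:moments} we use it to prove Theorems \ref{thm:moment} and \ref{thm:Lp}. Section \ref{sec:examples} gives examples that limit how far the bounds can be improved. Theorems \ref{thm:main} and \ref{thm:twosets} and the two corollaries are deduced in Section \ref{sec:structures}, and Section \ref{sec:conclusion} lists some questions that we leave open.

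\subsection*{Some notation}
The letters $c$ and $C$ stand for positive absolute constants, not necessarily the same at each appearance. Sets in the statements of results are non-empty, random variables take finitely many values, and $\log$ and the Shannon entropy $H$ are taken to base $2$. We write $I(X;Y\mid Z)$ for conditional mutual information.

Throughout, $G$ is a finite-dimensional vector space over $\F_2$ and $\Ghat$ is the space of linear forms on it. For $L\leq\Ghat$ we write $\pi_L:G\to G/L^\perp$ for the quotient map, so that $\pi_L x$ records the values at $x$ of the forms in $L$. The average of $f$ over a set $V$ is $\E_V f$, and $\norm{f}_{L^p(V)}=(\E_V\abs{f}^p)^{1/p}$. Finally, $f*h(x)=\E_{y\in G}f(y)h(x+y)$ and $\widehat f(\xi)=\E_{x\in G}f(x)(-1)^{\xi(x)}$.

\section{Proof of the entropy inequality for spread sources}\label{sec:flat}

The argument of this section is an induction over a class of objects that has to be closed under conditioning. We therefore allow our random variables to carry side information.

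\begin{defn}
A \emph{source} $\bX=(X\mid U)$ on $G$ consists of a $G$-valued random variable $X$ and an arbitrary random variable $U$ on the same probability space. Its \emph{deficiency}, and its deficiency on $L\leq\Ghat$, are
\[ D(\bX)=\dim G-H(X\mid U),\qquad D_L(\bX)=\dim L-H(\pi_LX\mid U). \]
For $\lambda>0$ we put
\[ e_\lambda(\bX)=\max_{L\leq\Ghat}\big(D_L(\bX)-\lambda\dim L\big)\geq0, \]
and we call $\bX$ \emph{$\lambda$-spread} if $e_\lambda(\bX)=0$. An ordinary random variable is regarded as a source with constant $U$.
\end{defn}

It is important that $L$ is not allowed to depend on $U$ here. If $L\leq M$ then $H(\pi_MX\mid \pi_LX,U)\leq\dim M-\dim L$, and so
\[ 0\leq D_L(\bX)\leq D_M(\bX)\leq D(\bX). \]

Let $(X',U')$ be an independent copy of $(X,U)$. The \emph{sum} and the \emph{fibre} of $\bX$ are the sources
\[ \bX^+=(X+X'\mid U,U'),\qquad \bX^-=(X\mid X+X',U,U'), \]
and we write $s(\bX)=D(\bX^+)$. By the chain rule, and because adding an independent variable does not decrease entropy,
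\begin{equation}\label{eq:basic}
D(\bX^+)+D(\bX^-)=2D(\bX),\qquad D_L(\bX^+)\leq D_L(\bX)\quad\text{for all $L$.}
\end{equation}
In particular $s(\bX)\leq D(\bX)$. Equality holds for the uniform distribution on a subspace, but for spread sources we can say much more.

\begin{theorem}\label{thm:flat}
Let $\gamma=1/4000$. Every $\lambda$-spread source $\bX$ satisfies $s(\bX)\leq32\lambda^\gamma D(\bX)$.
\end{theorem}

Define $\eta(\lambda)$ to be the least $\eta\geq0$ such that $s(\bX)\leq\eta D(\bX)$ for every $\lambda$-spread source on every $G$. This function is non-decreasing and at most $1$. We shall bound $\eta(\lambda)$ in terms of $\eta(8\lambda)$, using three lemmas.

\subsection*{Restricting to a subspace}
Let $M\leq\Ghat$, put $V=M^\perp$, and fix a linear projection $\phi:G\to V$. The \emph{restriction} of $\bX$ is the source
\[ \bX_M=(\phi X\mid U,\pi_MX) \]
on $V$. The subspaces of $\widehat V=\Ghat/M$ have the form $N/M$ with $M\leq N\leq\Ghat$. Since $X-\phi X$ is a function of $\pi_MX$, the chain rule gives
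\begin{equation}\label{eq:restrict}
D_{N/M}(\bX_M)=D_N(\bX)-D_M(\bX),
\end{equation}
and in particular $D(\bX_M)\leq D(\bX)$. For the same reason,
\begin{equation}\label{eq:restrictsum}
s(\bX_M)=\dim V-H(X+X'\mid U,U',\pi_MX,\pi_MX').
\end{equation}
As $X+X'$ and $\pi_MX$ together determine $\pi_MX'$, the entropy in \eqref{eq:restrictsum} equals
\[ H(X+X'\mid U,U')+H(\pi_MX\mid X+X',U,U')-2H(\pi_MX\mid U). \]
Therefore
\begin{equation}\label{eq:identity}
s(\bX_M)=s(\bX)+D_M(\bX^-)-2D_M(\bX).
\end{equation}

Thus, if the fibre of a spread source is concentrated in some quotient, then restricting increases $s$. This cannot happen to any great extent when $\bX$ is close to extremal, which is the content of the first lemma.

\begin{lemma}\label{lem:fibre}
For every source $\bX$ and every $\lambda>0$,
\[ s(\bX)+e_{4\lambda}(\bX^-)\leq\eta(2\lambda)D(\bX)+4e_\lambda(\bX). \]
\end{lemma}
\begin{proof}
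Let $L\leq\Ghat$, and choose $M\geq L$ to maximise $D_M(\bX)-2\lambda\dim M$. By \eqref{eq:restrict} the source $\bX_M$ is $2\lambda$-spread, so $s(\bX_M)\leq\eta(2\lambda)D(\bX)$. Comparing $M$ with $L$ shows that $D_M(\bX)-2\lambda\dim M\geq-2\lambda\dim L$, whence
\[ D_M(\bX)=2\big(D_M(\bX)-\lambda\dim M\big)-\big(D_M(\bX)-2\lambda\dim M\big)\leq2e_\lambda(\bX)+2\lambda\dim L. \]
Now $D_L(\bX^-)\leq D_M(\bX^-)$, so \eqref{eq:identity} gives
\[ s(\bX)+D_L(\bX^-)\leq s(\bX_M)+2D_M(\bX)\leq\eta(2\lambda)D(\bX)+4e_\lambda(\bX)+4\lambda\dim L. \]
Subtracting $4\lambda\dim L$ and maximising over $L$ completes the proof.
\end{proof}

\subsection*{Finding subspaces in sums of fibres}
The entropic Ruzsa distance between $G$-valued random variables $Q$ and $R$ is
\[ d[Q;R]=H(Q'+R')-\tfrac12H(Q)-\tfrac12H(R), \]
where $Q'$ and $R'$ are independent and distributed as $Q$ and $R$. It is unchanged if either variable is translated. We use two results from \cite{GGMT}.

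\begin{theorem}[{Polynomial Freiman--Ruzsa theorem \cite[Theorem 1.8]{GGMT}}]\label{thm:PFR}
For every $G$-valued random variable $Q$ there is a subspace $E\leq G$ such that $2d[Q;U_E]\leq11d[Q;Q]$, where $U_E$ is uniform on $E$.
\end{theorem}

\begin{lemma}[{Entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT}}]\label{lem:BSG}
Let $Q,R$ be jointly distributed $G$-valued random variables and let $P=Q+R$. Then
\[ \sum_z\P(P=z)\,d\big[(Q\mid P=z);(R\mid P=z)\big]\leq3I(Q;R)+2H(P)-H(Q)-H(R). \]
\end{lemma}

The next lemma is the fibring identity and endgame of \cite{GGMT}, written in terms of sources.

\begin{lemma}\label{lem:endgame}
Let $\bX$ be a source and put $J=s(\bX^+)+s(\bX^-)-2s(\bX)$. Write $\bX^-=(Y\mid T)$, and let $(Y',T')$ be an independent copy of $(Y,T)$. Then $J\geq0$, and there is a subspace $L=L(T,T')\leq\Ghat$, determined by $T$ and $T'$, such that
\[ \E\dim L\geq s(\bX^-)-33J\qquad\text{and}\qquad H\big(\pi_L(Y+Y')\mid T,T'\big)\leq33J. \]
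\end{lemma}
\begin{proof}
Let $n=\dim G$ and let $(X_i,U_i)$, $1\leq i\leq4$, be independent copies of $(X,U)$. We may take
\[ Y=X_1,\quad T=(X_1+X_2,U_1,U_2),\qquad Y'=X_3,\quad T'=(X_3+X_4,U_3,U_4). \]
Put $\Sigma=(X_1+X_2+X_3+X_4,U_1,U_2,U_3,U_4)$ and
\[ P=X_1+X_2,\qquad Q=X_1+X_3,\qquad R=X_2+X_3. \]
Then $P=Q+R$, and the pairs $(T,T')$ and $(P,\Sigma)$ determine one another. Hence
\[ H(P\mid\Sigma)=2\big(n-s(\bX)\big)-\big(n-s(\bX^+)\big),\qquad H(Q\mid P,\Sigma)=n-s(\bX^-). \]
Permuting the four indices preserves both the joint distribution and the information in $\Sigma$. So $P$, $Q$ and $R$ have the same entropy given $\Sigma$, and
\[ I(Q;R\mid\Sigma)=I(Q;P\mid\Sigma)=H(P\mid\Sigma)-H(Q\mid P,\Sigma)=J. \]
In particular $J\geq0$.

For a value $\omega$ of $(T,T')$, let $Q_\omega$ be $Q$ conditioned on $(T,T')=\omega$. Once $P$ is fixed, $R$ is a translate of $Q$. Applying Lemma \ref{lem:BSG} conditionally on each value of $\Sigma$ and averaging, we obtain $\E_\omega\, d[Q_\omega;Q_\omega]\leq3J$. Theorem \ref{thm:PFR} then provides subspaces $E=E_\omega$ with $\E_\omega\,2d[Q_\omega;U_{E}]\leq33J$. Let $L=E^\perp$. With $U_E$ independent of $Q_\omega$,
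\[ 2d[Q_\omega;U_E]=\big(H(Q_\omega+U_E)-\dim E\big)+\big(H(Q_\omega+U_E)-H(Q_\omega)\big). \]
Both brackets are non-negative. The first equals $H(\pi_LQ_\omega)$, and the second is at least $\dim E-H(Q_\omega)=D(Q_\omega)-\dim L$. Since $Q=Y+Y'$ and $\E_\omega D(Q_\omega)=s(\bX^-)$, averaging over $\omega$ gives both claims.
\end{proof}

The subspace just found depends on the side information of both summands, so spreadness does not apply to it directly. We get around this by adding together several independent samples of it, as in \cite{CZ}.

\begin{lemma}\label{lem:global}
Let $\bY=(Y\mid T)$ be a source and $(Y',T')$ an independent copy of $(Y,T)$. Suppose that $L=L(T,T')\leq\Ghat$ satisfies $H(\pi_L(Y+Y')\mid T,T')\leq\delta$. Then, for every $\nu>0$,
\[ \E\dim L\leq2\nu D(\bY)+e_\nu(\bY)+3\delta. \]
\end{lemma}
\begin{proof}
Write $Y_t$ for $Y$ conditioned on $T=t$. Put $r=\lceil1/\nu\rceil$, let $T_0,\dots,T_r$ be independent copies of $T$, and set
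\[ L_j=L(T_0,T_j),\qquad M_j=L_1+\dots+L_j,\qquad M_0=\{0\}. \]
Below, entropies and deficiencies of the variables $Y_{T_i}$ are computed for fixed $T_0,\dots,T_r$, and $\E$ is the average over $T_0,\dots,T_r$. Given $(T,T')$ the variables $Y$ and $Y'$ are independent, so the hypothesis implies that
\begin{equation}\label{eq:both}
\E\, H(\pi_{L_j}Y_{T_0})\leq\delta\qquad\text{and}\qquad\E\, H(\pi_{L_j}Y_{T_j})\leq\delta\qquad(1\leq j\leq r).
\end{equation}

The values of $\pi_{L_1},\dots,\pi_{L_j}$ determine that of $\pi_{M_j}$. Hence
\[ \dim M_j=D_{M_j}(Y_{T_0})+H(\pi_{M_j}Y_{T_0})\leq D(Y_{T_0})+\sum_{i=1}^jH(\pi_{L_i}Y_{T_0}), \]
and so
\begin{equation}\label{eq:dimM}
\E\dim M_j\leq D(\bY)+j\delta\qquad(0\leq j\leq r).
\end{equation}
By the case $j=r$ and the pigeonhole principle, there is some $1\leq j\leq r$ with
\[ \E(\dim M_j-\dim M_{j-1})\leq\nu D(\bY)+\delta. \]
Fix this $j$ and put $N=L_j\cap M_{j-1}$. As $\dim L_j=\dim N+\dim M_j-\dim M_{j-1}$, we have
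\begin{equation}\label{eq:LN}
\E\dim L\leq\E\dim N+\nu D(\bY)+\delta.
\end{equation}

To bound $\dim N$ we use the other summand:
\[ \dim N=D_N(Y_{T_j})+H(\pi_NY_{T_j})\leq D_{M_{j-1}}(Y_{T_j})+H(\pi_{L_j}Y_{T_j}). \]
The subspace $M_{j-1}$ is independent of $T_j$, so the first term on the right has mean $\E\, D_{M_{j-1}}(\bY)\leq e_\nu(\bY)+\nu\,\E\dim M_{j-1}$. Using \eqref{eq:both}, \eqref{eq:dimM} and $\nu(j-1)\leq1$, we find that
\[ \E\dim N\leq e_\nu(\bY)+\nu D(\bY)+2\delta. \]
Together with \eqref{eq:LN}, this proves the lemma.
\end{proof}

\subsection*{Completing the induction}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\bX$ be $\lambda$-spread, and write
\[ a=D(\bX),\qquad b=s(\bX),\qquad\eta'=\eta(8\lambda),\qquad\Delta=\eta'a-b\geq0. \]
Lemma \ref{lem:fibre} gives $e_{4\lambda}(\bX^-)\leq\Delta$. By \eqref{eq:basic} we have $D(\bX^-)=2a-b$, so the same lemma, applied to $\bX^-$ with $4\lambda$ in place of $\lambda$, gives
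\[ s(\bX^-)\leq\eta'(2a-b)+4\Delta. \]
Again by \eqref{eq:basic}, the source $\bX^+$ is $\lambda$-spread, and so $s(\bX^+)\leq\eta'b\leq b$. The quantity $J$ of Lemma \ref{lem:endgame} therefore satisfies
\[ J\leq2\eta'a+4\Delta-2b=6\Delta. \]
Since $J\geq0$, we also have $s(\bX^-)\geq2b-s(\bX^+)\geq b$.

Put $\delta=198\Delta\geq33J$. We take $L$ from Lemma \ref{lem:endgame} and apply Lemma \ref{lem:global} to $\bX^-$ with $\nu=4\lambda$. This yields
\[ b-\delta\leq\E\dim L\leq16\lambda a+\Delta+3\delta. \]
Thus $b\leq16\lambda a+793\Delta\leq16\lambda a+799(\eta'a-b)$. As $\bX$ was an arbitrary $\lambda$-spread source, we conclude that
\begin{equation}\label{eq:recurrence}
\eta(\lambda)\leq\tfrac1{50}\lambda+\big(1-\tfrac1{800}\big)\eta(8\lambda).
\end{equation}

The bound $\eta(\lambda)\leq32\lambda^\gamma$ is trivial for $\lambda\geq1$. Our choice of $\gamma$ ensures that $(1-\frac1{800})8^\gamma\leq1-\frac1{1600}$. So if $\lambda<1$ and the bound holds for $8\lambda$, then \eqref{eq:recurrence} gives
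\[ \eta(\lambda)\leq\tfrac1{50}\lambda^\gamma+\big(1-\tfrac1{1600}\big)32\lambda^\gamma=32\lambda^\gamma. \]
By induction on $k$ the bound holds for all $\lambda\geq8^{-k}$, and hence for all $\lambda>0$.
\end{proof}

We shall use the theorem only through the following consequence, in which side information no longer appears.

\begin{corollary}\label{cor:flat}
Let $X$ be a $G$-valued random variable, let $Z$ be the sum of two independent copies of $X$, and let $\lambda>0$. Then there is a subspace $V\leq G$ of codimension at most $D(X)/\lambda$ such that
\[ \dim V-H(Z\mid Z+V)\leq32\lambda^\gamma D(X), \]
where $Z+V$ denotes the coset of $V$ that contains $Z$.
\end{corollary}
\begin{proof}
Choose $M\leq\Ghat$ to maximise $D_M(X)-\lambda\dim M$, and let $V=M^\perp$. Comparison with the zero subspace gives $\lambda\dim M\leq D(X)$. By \eqref{eq:restrict} the restriction $X_M$ is $\lambda$-spread, so $s(X_M)\leq32\lambda^\gamma D(X)$. Writing $Z=X+X'$, the coset $Z+V$ is determined by $\pi_MX$ and $\pi_MX'$, and the result follows from \eqref{eq:restrictsum}.
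\end{proof}

\section{Sifting and the $L^p$-estimates}\label{sec:moments}

We now turn Corollary \ref{cor:flat} into statements about convolutions. Let $A\subset G$ have density $\alpha$, and put
\[ g=\mu_A*\mu_A,\qquad d=\log(1/\alpha),\qquad\Phi_q(V)=\log\norm{g}_{L^q(V)}. \]
The Fourier coefficients of $g$ are non-negative, and hence so are those of $g^q$ for every positive integer $q$. For a subspace $V$ and any $x\in G$ we therefore have
\begin{equation}\label{eq:coset}
\E_{x+V}\,g^q=\sum_{\xi\in V^\perp}\widehat{g^q}(\xi)(-1)^{\xi(x)}\leq\E_V\, g^q.
\end{equation}
The same formula gives $\E_V\,g\geq\widehat g(0)=1$. Since also $0\leq g\leq1/\alpha$, for all real $q\geq1$ we have
\begin{equation}\label{eq:range}
0\leq\Phi_1(V)\leq\Phi_q(V)\leq d.
\end{equation}

The following lemma halves the exponent at the cost of passing to a subspace. The random sets in its proof are those of the Kelley--Meka sifting argument \cite{KM,BS}, a form of dependent random choice.

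\begin{lemma}\label{lem:halve}
Let $V\leq G$, let $q$ be a positive integer, and let $\lambda,\theta>0$. Then there is a subspace $V'\leq V$ such that
\[ \Phi_{2q}(V)\leq\Phi_q(V')-\theta\codim_VV'+\big(64\lambda^\gamma+2q\theta/\lambda\big)d. \]
\end{lemma}
\begin{proof}
Put $m=2q$. For $t\in G^m$ define
\[ A_t=\{x\in V:x+t_i\in A\text{ for all }1\leq i\leq m\},\qquad\beta_t=\abs{A_t}/\abs{V}. \]
If $t$ is uniform on $G^m$, then a given $x\in V$ lies in $A_t$ with probability $\alpha^m$, and given $x,x'\in V$ both lie in $A_t$ with probability $\alpha^{2m}g(x+x')^m$. Thus
\begin{equation}\label{eq:beta}
\E_{t\in G^m}\,\beta_t=\alpha^m,\qquad\E_{t\in G^m}\,\beta_t^2=\alpha^{2m}\,\E_V\,g^m\geq\alpha^{2m}.
\end{equation}

Now choose $(T,X,X')$ uniformly from the set of triples $(t,x,x')$ with $x,x'\in A_t$, and let $Z=X+X'$. Then $Z$ has density $g^m/\E_V\,g^m$ with respect to the uniform measure on $V$. Relative entropy is non-negative, so
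\begin{equation}\label{eq:lower}
\E\log g(Z)\geq\Phi_m(V).
\end{equation}
The probability that $T=t$ is proportional to $\beta_t^2$. Given $T=t$, the variables $X$ and $X'$ are independent and uniform on $A_t$, so their deficiency in $V$ is $a_t=\log(1/\beta_t)$. By \eqref{eq:beta} we have $\E\,\beta_T^{-1}\leq\alpha^{-m}$, and Jensen's inequality gives
\begin{equation}\label{eq:at}
\E\, a_T\leq md.
\end{equation}

For each possible value $t$ of $T$, Corollary \ref{cor:flat}, applied inside $V$, provides $V_t\leq V$ with
\[ \codim_VV_t\leq a_t/\lambda,\qquad\dim V_t-H(Z\mid Z+V_t,\,T=t)\leq32\lambda^\gamma a_t. \]
If $Y$ is a random element of a finite set $\Omega$, and $F:\Omega\to[0,\infty)$ is positive on the support of $Y$, then Jensen's inequality gives
\[ \E\log F(Y)\leq\log\E_\Omega F+\log\abs{\Omega}-H(Y). \]
We apply this with $F=g^q$ on each coset of $V_t$, use \eqref{eq:coset}, and average over the coset containing $Z$. The result is
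\[ q\,\E\big(\log g(Z)\mid T=t\big)\leq q\,\Phi_q(V_t)+32\lambda^\gamma a_t. \]
Averaging over $t$ and using \eqref{eq:lower} and \eqref{eq:at}, we obtain
\[ \Phi_{2q}(V)\leq\E\,\Phi_q(V_T)+64\lambda^\gamma d,\qquad\E\codim_VV_T\leq2qd/\lambda. \]
It remains to take $V'=V_t$ for a value $t$ at which $\Phi_q(V_t)-\theta\codim_VV_t$ is at least its mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
If $\theta q\geq1$ then the result follows from \eqref{eq:range}, so suppose that $\theta q<1$. Let $k\geq0$ be the least integer with $2^k\geq q$. Starting from $\Phi_q(V)\leq\Phi_{2^k}(V)$, we apply Lemma \ref{lem:halve} for $j=k-1,\dots,0$ in turn, each time to the subspace produced by the previous step, with $2^j$ in place of $q$ and with $\lambda=(2^j\theta)^{1/2}\leq1$. Step $j$ contributes an error of at most $66(2^j\theta)^{\gamma/2}d$. The codimensions add, so we end with a subspace $V'\leq V$ for which
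\[ \Phi_q(V)\leq\Phi_1(V')-\theta\codim_VV'+66d\sum_{j=0}^{k-1}(2^j\theta)^{\gamma/2}. \]
The last term is at most $C_0(\theta q)^{\gamma/2}d$, where $C_0=66/(1-2^{-\gamma/2})$.
\end{proof}

To pass from upper bounds on moments to concentration we use positive-definiteness, following the unbalancing argument of \cite{KM}. For $\epsilon\in(0,1)$ and $p,\ell\geq1$, define
\begin{equation}\label{eq:theta}
\theta(p,\epsilon,\ell)=\frac{\epsilon}{3p}\left(\frac{\epsilon}{3C_0\ell}\right)^{2/\gamma}.
\end{equation}

\begin{proposition}\label{prop:conc}
Let $p$ be a positive even integer, let $\epsilon\in(0,1)$ and $\ell\geq\max(1,d)$, and put $\theta=\theta(p,\epsilon,\ell)$. Suppose that $V\leq G$ satisfies
\[ \Phi_1(V')\leq\Phi_1(V)+\theta\codim_VV'\quad\text{for all $V'\leq V$.} \]
Then $\norm{g-\kappa}_{L^p(V)}\leq\epsilon\kappa$, where $\kappa=\E_V\,g\geq1$.
\end{proposition}
\begin{proof}
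Let $h$ be the restriction of $g/\kappa$ to $V$, and let $q=\lceil2p/\epsilon\rceil\leq3p/\epsilon$. By Theorem \ref{thm:moment}, with the constants found in its proof,
\[ \log\norm{h}_{L^q(V)}\leq C_0(\theta q)^{\gamma/2}\ell\leq\epsilon/3\leq p/q. \]
So $\E_V\,h^q\leq2^p$. The function $h$ has mean $1$ and non-negative Fourier coefficients on $V$. Hence $h-1$ also has non-negative Fourier coefficients, and $\E_V(h-1)^j\geq0$ for all integers $j\geq0$. It follows that
\[ 2^p\geq\sum_{j=0}^q\binom qj\E_V(h-1)^j\geq\binom qp\E_V(h-1)^p\geq(q/p)^p\,\norm{h-1}_{L^p(V)}^p, \]
and so $\norm{h-1}_{L^p(V)}\leq2p/q\leq\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Increasing $p$ by a factor of at most $2$, we may assume that it is an even integer. Let $\theta=\theta(p,\epsilon,\cL(\alpha))$, and choose $V$ to maximise $\Phi_1(V)-\theta\codim V$. By maximality, Proposition \ref{prop:conc} applies to $V$. Comparing $V$ with the whole space and using \eqref{eq:range}, we get $\codim V\leq d/\theta\leq Cp\,(\cL(\alpha)/\epsilon)^{8001}$.
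\end{proof}

For two different sets we first localise both of them to cosets, as in \cite{KM}.

\begin{theorem}\label{thm:LpTwo}
Let $\epsilon\in(0,1)$ and $p\geq1$, and let $A,B\subset G$ have densities $\alpha$ and $\beta$. Then there are a subspace $V$ of codimension at most $Cp\,(\cL(\alpha\beta)/\epsilon)^C$ and points $x,y\in G$ such that the sets $A'=(A+x)\cap V$ and $B'=(B+y)\cap V$ have densities $\alpha',\beta'$ in $V$ with $\alpha'\beta'\geq\alpha\beta$, and
\[ \norm{\mu_{A'}*\mu_{B'}-1}_{L^p(V)}\leq\epsilon. \]
Here the functions $\mu_{A'},\mu_{B'}$ and their convolution are normalised with respect to $V$.
\end{theorem}
\begin{proof}
Again we may assume that $p$ is an even integer. Let $\ell=\cL(\alpha\beta)$ and $\theta=\theta(p,\epsilon,\ell)$, and choose $V$, $x$ and $y$ to maximise $\alpha'\beta'2^{-\theta\codim V}$. Comparison with $V=G$ gives $\alpha'\beta'\geq\alpha\beta$ and $\codim V\leq\ell/\theta$. From now on we work inside $V$.

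Let $V'\leq V$. The set $B'$ has density at least $\beta'$ on some coset of $V'$. By maximality, $A'$ must therefore have density at most $2^{\theta\codim_VV'}\alpha'$ on every coset of $V'$. Consequently
\[ \E_{V'}\,\mu_{A'}*\mu_{A'}=\E_{a\in A'}\,\E_{a+V'}\,\mu_{A'}\leq2^{\theta\codim_VV'}. \]
Proposition \ref{prop:conc}, with $V$ as the ambient space and $\kappa=1$, gives $\norm{\mu_{A'}*\mu_{A'}-1}_{L^p(V)}\leq\epsilon$. The same holds for $B'$. Finally,
\[ \norm{\mu_{A'}*\mu_{B'}-1}_{L^p(V)}^p=\sum_{\substack{\xi_1,\dots,\xi_p\in\widehat V\setminus\{0\}\\ \xi_1+\dots+\xi_p=0}}\ \prod_{i=1}^p\widehat{\mu_{A'}}(\xi_i)\,\widehat{\mu_{B'}}(\xi_i). \]
By the Cauchy--Schwarz inequality this is at most the geometric mean of the corresponding sums for the pairs $(A',A')$ and $(B',B')$, and so at most $\epsilon^p$.
\end{proof}

\section{Examples}\label{sec:examples}

Let $A\subset\F_2^n$ be a random set containing each point independently with probability $1/2$. With high probability $g=\mu_A*\mu_A$ equals $2+o(1)$ at zero and $1+o(1)$ everywhere else, which is why zero is excluded in Theorem \ref{thm:main}. If $V$ and $\kappa$ satisfy the conclusion of Theorem \ref{thm:Lp} with $p=n$ and $\epsilon=1/10$, then $\abs{g-\kappa}\leq\kappa/5$ at every point of $V$, and this forces $V=\{0\}$. So the codimension in that theorem must be allowed to grow linearly in $p$.

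Our remaining examples are built from Hamming balls, the finite field form \cite{Gr05} of Ruzsa's niveau sets \cite{Ru}. Their popular differences were studied by Wolf \cite{Wo}. We write $\abs{x}$ for the Hamming weight of $x$.

\subsection*{Nearly constant convolutions}

\begin{proposition}\label{prop:ball}
Let $\tau$ be a sufficiently large number, let $n$ be sufficiently large in terms of $\tau$, and let $A=\{x\in\F_2^n:n-2\abs{x}\geq\tau\sqrt n\}$. Then the density $\alpha$ of $A$ satisfies $c\tau^2\leq\cL(\alpha)\leq C\tau^2$, and any subspace $W$ satisfying the conclusion of Theorem \ref{thm:main} with $\epsilon=1/2$ has
\[ \dim W\leq C\,\frac{\log\cL(\alpha)}{\cL(\alpha)}\,n. \]
\end{proposition}
\begin{proof}
For $\rho\in[-1,1]$, let $\Psi(\rho)$ be the probability that two jointly Gaussian standard normal variables with correlation $\rho$ are both at least $\tau$. This is continuous in $\rho$. By the central limit theorem, $\alpha^2\to\Psi(0)$ as $n\to\infty$, which gives the first claim, and
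\[ \mu_A*\mu_A(z)=\Psi(1-2\abs{z}/n)/\Psi(0)+o(1) \]
uniformly in $z$. For $\abs{\rho}<1$, let $\varphi_\rho$ be the joint density of the two variables. The identity $\partial_\rho\varphi_\rho(u,v)=\partial_u\partial_v\varphi_\rho(u,v)$ gives $\Psi'(\rho)=\varphi_\rho(\tau,\tau)$. By log-concavity,
\[ \varphi_\rho(\tau+u,\tau+v)\leq\varphi_\rho(\tau,\tau)\,e^{-\tau(u+v)/(1+\rho)}, \]
and integrating over $u,v\geq0$ gives $\Psi(\rho)\leq4\Psi'(\rho)/\tau^2$. Thus $(\ln\Psi)'\geq\tau^2/4$.

For large $n$, the values $\Psi(1-2\abs{w}/n)/\Psi(0)$ with $w\in W\setminus\{0\}$ all lie in $[\kappa/3,2\kappa]$. The weights $\abs{w}$ therefore lie in an interval of length $2n\ln6/\tau^2$, and so take at most $k=\lfloor5n/\tau^2\rfloor$ values. By a theorem of Delsarte \cite{De}, a subset of $\F_2^n$ with at most $k$ distinct non-zero distances has at most $\sum_{i\leq k}\binom ni\leq(en/k)^k$ elements. Hence $\dim W\leq Cn\tau^{-2}\log\tau$.
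\end{proof}

\subsection*{Sumsets without large subspaces}
For a positive integer $t$, put $m=t^2$ and
\[ B_t=\{x\in\F_2^m:\abs{x}\leq(m-t)/2\}. \]
The density of $B_t$ lies between some absolute constant $c_1>0$ and $1/2$, and every element of $B_t+B_t$ has weight at most $m-t$. An affine subspace of dimension $j$ projects onto some $j$ of the coordinates, and so contains a vector of weight at least $j$. Therefore
\begin{equation}\label{eq:niveau}
\text{$B_t+B_t$ contains no affine subspace of codimension less than $t$.}
\end{equation}

\begin{proposition}\label{prop:sparse}
For all integers $1\leq t\leq n$ there is a set $A\subset\F_2^n$ of density at least $2^{-Cn/t}$ such that $A+A$ contains no affine subspace of dimension $2t^2$.
\end{proposition}
\begin{proof}
Let $r=\lfloor2n/t\rfloor+1$, and let $\psi_1,\dots,\psi_r:\F_2^n\to\F_2^m$ be independent uniformly random linear maps. Fix a subspace $W$ of dimension $2m$. If $\psi_i(W)$ has codimension at least $t$, then some $t$ independent linear forms vanish on it, and this has probability at most $2^{tm}2^{-2tm}$. There are at most $2^{2mn}$ choices of $W$, and $2^{2mn-rtm}<1$. We can thus fix the maps so that, for every such $W$, some $\psi_i(W)$ has codimension less than $t$.

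By averaging, there are $y_1,\dots,y_r\in\F_2^m$ for which $A=\bigcap_i\psi_i^{-1}(B_t+y_i)$ has density at least $c_1^r$. Since $\psi_i(A+A)\subset B_t+B_t$ for every $i$, the result follows from \eqref{eq:niveau}.
\end{proof}

Fixing $t$ and letting $n$ grow shows that the exponent in Theorem \ref{thm:twosets} cannot be less than $1$. Our last example shows that the exponent of $\cL$ in Theorems \ref{thm:Lp} and \ref{thm:LpTwo} cannot equal $1$, even for $p=1$. Products of Hamming balls are used in \cite{HKL} to obstruct almost-periodicity. Here the obstruction lies in the support of the convolution.

\begin{proposition}\label{prop:half}
There are sets $A$ of arbitrarily small density $\alpha$ such that every affine subspace $V$ with $\abs{V\cap(A+A)}\geq\abs{V}/2$ has codimension at least $c\,\cL(\alpha)\sqrt{\log\cL(\alpha)}$.
\end{proposition}
\begin{proof}
Let $r=2^{m+1}$ and let $A\subset(\F_2^m)^r$ be the Cartesian product of $r$ copies of $B_t$. Then $r\leq\cL(\alpha)\leq Cr$, so it suffices to show that $\codim V\geq rt/2$.

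Let $(z_1,\dots,z_r)$ be uniform on $V$. Given $z_1,\dots,z_{i-1}$, the block $z_i$ is uniform on a coset of a fixed subspace $V_i\leq\F_2^m$, and $\sum_i\codim V_i=\codim V$. If this sum is less than $rt/2$, then $\codim V_i<t$ for at least $r/2=2^m$ indices $i$. For each of these, \eqref{eq:niveau} shows that the conditional probability that $z_i\in B_t+B_t$ is at most $1-2^{-m}$. So $A+A$ has density at most $(1-2^{-m})^{2^m}<1/2$ on $V$.
\end{proof}

\section{Structures in sumsets}\label{sec:structures}

We can now deduce the remaining results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $g=\mu_A*\mu_A$. By Theorem \ref{thm:Lp} there is a number $\Lambda\leq C(\cL(\alpha)/\epsilon)^C$ with the following property: for every $p\geq1$ there are $\kappa\geq1$ and a subspace $V$ of codimension at most $\Lambda p$ with $\norm{g-\kappa}_{L^p(V)}\leq\epsilon\kappa/3$. Take $p=\lfloor n/(\Lambda+1)\rfloor$. It suffices to find a suitable $W$ of dimension $p$, and we may assume that $p\geq1$.

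We have $\dim V\geq p$, and by Markov's inequality at most $3^{-p}\abs{V}$ points $z\in V$ satisfy $\abs{g(z)-\kappa}>\epsilon\kappa$. A uniformly random $p$-dimensional subspace of $V$ contains a given non-zero point with probability
\[ \frac{2^p-1}{\abs{V}-1}\leq\frac{2^p}{\abs{V}}. \]
The expected number of non-zero exceptional points in it is thus at most $(2/3)^p<1$, so some $W$ contains none. The last assertion of the theorem holds because $\kappa\geq1$ and $g(0)=1/\alpha\geq1$.
\end{proof}

For the next two proofs we apply Theorem \ref{thm:LpTwo} with $\epsilon=1/3$. As $\mu_{A'}*\mu_{B'}$ vanishes outside $A'+B'$, we obtain a number $\Lambda\leq C\cL(\alpha\beta)^C$ such that, for each $p\geq1$, there are a subspace $V$ and a point $u$ with
\begin{equation}\label{eq:most}
\codim V\leq\Lambda p,\qquad\abs{(u+V)\setminus(A+B)}\leq3^{-p}\abs{V}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:twosets}]
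Take $p=\lfloor n/(\Lambda+1)\rfloor$, which we may assume is positive. The subspace $V$ in \eqref{eq:most} has a subspace $W$ of dimension $p$. The set $u+V$ is a disjoint union of $2^{-p}\abs{V}$ cosets of $W$, so by \eqref{eq:most} one of them lies in $A+B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
Take $p=\cL(\sigma)$ in \eqref{eq:most}, so that $3^{-p}<\sigma$. By averaging, there is a coset $z+V$ such that $S'=S\cap(z+V)$ has at least $\sigma\abs{V}$ elements. For each $v\in u+z+V$ the set $v+S'$ lies in $u+V$, and so by \eqref{eq:most} it meets $A+B$. Hence $u+z+V\subset A+B+S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:doubling}]
We use the Green--Ruzsa modelling lemma \cite{GR} in the form of \cite[Lemma 5.6]{Si}. It provides a set $B\subset\F_2^m$ with $2^m\leq K^8\abs{A}$ and a Freiman $4$-isomorphism $\varphi:B\to A$. That is, $\varphi$ is a bijection, and two sums of four elements of $B$ are equal exactly when the sums of their images are equal.

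The set $B$ has density at least $K^{-8}$, and $m\geq\log\abs{A}$. By Theorem \ref{thm:main} with $\epsilon=1/2$, the set $B+B$ contains a subspace $W$ of the required dimension. The formula $\psi(b+b')=\varphi(b)+\varphi(b')$ defines an injection $\psi:B+B\to A+A$ with $\psi(0)=0$, and $\psi$ respects all relations $x_1+x_2=x_3+x_4$ in $B+B$. So $\psi$ is linear on $W$, and $\psi(W)$ is a subspace of $A+A$ of the same dimension.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\subsection*{Other groups}
Our proof is restricted to characteristic $2$, which enters through the relation $P=Q+R$ between the three symmetric variables in Lemma \ref{lem:endgame}. We expect Theorem \ref{thm:flat} to hold over every finite field. An analogue of Theorem \ref{thm:LpTwo} for Bohr sets should give progressions in sumsets of integers of roughly the length $\exp(c\sqrt{\log N})$ found by Green \cite{Gr02}, with a polylogarithmic dependence on the densities. We have not proved either extension.

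\subsection*{The Polynomial Bogolyubov--Ruzsa Conjecture}
Theorem \ref{thm:sisask} verifies this conjecture, with two summands, for sets of bounded VC-dimension. The results here do not prove it for general sets with any fixed number of summands. Proposition \ref{prop:half} shows that it cannot be proved by first covering most of an affine subspace of codimension $O(\log(2/\alpha))$ by $A+A$.

\subsection*{Questions}
Does Theorem \ref{thm:flat} hold with $\gamma=1$, after adjusting the constant? A single slightly biased bit shows that no larger exponent is possible.

What are the correct exponents in Theorems \ref{thm:main} and \ref{thm:twosets}? In particular, Proposition \ref{prop:sparse} is vacuous when $\log(1/\alpha)$ is much smaller than $\sqrt n$. Does $A+A$ contain a subspace of dimension $cn$ throughout that range?

\end{document}
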